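# Acylindrically Hyperbolic Groups and Amalgams are Not Equational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sela proved that free and torsion-free hyperbolic groups are not equational, and Müller and Sklinos extended this to free products. We show that in a group that is interpretable in an equational theory, every unimodular equation in one unknown with generic coefficients has a solution. It follows that no equational theory interprets an acylindrically hyperbolic group, a non-degenerate amalgam over an arbitrary subgroup, or a finitely generated linear group that is not virtually abelian. The same method shows that infinite equational fields are separably closed.

&nbsp;

Sela proved that non-abelian free groups and non-elementary torsion-free hyperbolic groups are stable [Se1], but not equational [Se2]. His proof of the second result uses quantifier elimination and envelopes of definable sets. Müller and Sklinos [Mu-Sk] found a combinatorial proof for free groups. With the help of [Se3], they extended the result to all non-trivial free products other than $\mathbb Z_2*\mathbb Z_2$. Both proofs depend on detailed knowledge of the elementary theory of the group.

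In this note we derive an algebraic property that is shared by all equational groups, and then check that it fails in large classes of groups. No prior knowledge of their elementary theories is needed.

Equationality is due to Srour (see [Pi-Sr]). A formula $\psi(x;y)$ is *equational* if the finite intersections of its instances $\psi(x;b)$ satisfy the descending chain condition in every model. A theory is *equational* if every formula $\varphi(x;y)$ is equivalent to a Boolean combination of equational formulas in the same variables. Equational theories are stable. The converse fails, as was first shown in [Hr-Sr] (see also [MP-Zi2]).

**Theorem 1.** *A group $G$ that satisfies one of the following conditions is not interpretable in any equational theory. In particular, neither $G$ nor any expansion of $G$ is equational.*

1. *A finite index subgroup of $G$ acts on a simplicial tree, and contains two hyperbolic elements with disjoint axes.*
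2. *A finite index subgroup of $G$ maps onto an acylindrically hyperbolic group.*
3. *Every finite index subgroup of $G$ has a finite quotient that is not solvable.*
4. *$G$ has trivial positive theory, i.e., every positive sentence that holds in $G$ holds in all groups.*
5. *$G$ is finitely generated, linear over a field, and not virtually abelian.*

Part (1) covers every amalgam $A*_CB$ with $[A:C]\ge3$ and $[B:C]\ge2$, and every non-ascending HNN extension, with no condition on the edge group. The case $C=1$ is the theorem of Müller and Sklinos. Part (2) covers all non-elementary hyperbolic groups, with or without torsion. For groups with trivial positive theory, which include some Tarski monsters, see [An-Fr], [CGN] and [CFH]. The assertion about interpretations appears to be new even for free groups. Unlike [Se2] and [Mu-Sk], we do not obtain a witnessing formula in which $x$ is a single variable.

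The group $SL_2(\mathbb C)$ is interpretable in the equational theory of algebraically closed fields. It acts on $\mathbb H^3$ and, through a valuation on $\mathbb C$, on a real tree, in both cases with disjoint axes. Hence (1) fails for real trees, (2) fails for general non-elementary actions on hyperbolic spaces, and (5) fails without finite generation.

Theorem 1 is deduced from the following result. We call a subset $Y$ of a group $G$ *syndetic* if $G=YE$ for a finite set $E$.

**Theorem 2.** *Let $G$ be interpretable in an equational theory, and let $w(t_1,\dots,t_m,z)$ be a word in which $z$ has exponent sum $1$. If $t_1,\dots,t_m,z$ are independent realizations of the principal generic type of $G$, then so are $t_1,\dots,t_m,w(t_1,\dots,t_m,z)$. In particular, the set*
$$S_w=\{(t_1,\dots,t_m,h)\ :\ \exists z\ \ w(t_1,\dots,t_m,z)=h\}$$
*belongs to the principal generic type of $G^{m+1}$, and is syndetic in $G^{m+1}$.*

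Let $T$ be an equational theory, and let $M$ be a model in which our groups are interpreted. Equationality is invariant under naming parameters and under bi-interpretations [Ju], so we may add imaginaries and name the elements of $M$. We work in a monster model, and all parameter sets contain $M$.

We use the following standard facts on a group $\Gamma$ that is definable over $M$ (see chapter 5 in [Po]). Its connected component $\Gamma^\circ$ contains a unique generic type $p_\Gamma$, the principal one, which is definable over $M$. We say that an element is *generic over $C$* if it realizes $p_\Gamma|C$. This property is preserved by left and right multiplication by $C$-definable elements of $\Gamma^\circ$, and by $C$-definable automorphisms. A generic element of a direct product is a tuple of independent generic elements of the factors. Every set in $p_\Gamma$ is syndetic.

As in [Hr-Sr], [Mu-Sk] and [MP-Zi2], the proof rests on finding two types that specialize to each other. To build them we insert generic elements between the factors of a product. With two factors, this is the role of the variable $u$ in [Se2]. With many factors, it is a model theoretic version of Kilian's randomization of group products [Ki].

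For $\gamma\in\Gamma^\circ$ and $n\ge1$, choose $u_1,\dots,u_{2n}$ with $u_1\cdots u_{2n}=\gamma$, so that the tuple of partial products $(u_1\cdots u_k)_{k<2n}$ is generic in $\Gamma^{2n-1}$ over $M\gamma$. Set
$$[\gamma]_n=\operatorname{tp}(u_1,u_3,\dots,u_{2n-1}\,;\,u_2,u_4,\dots,u_{2n}/M).$$
This type depends only on $\operatorname{tp}(\gamma/M)$, and determines it.

Let $A$ be another group that is definable over $M$. We call a map $f:A^\circ\to\Gamma^\circ$ *split over $C$, of length $n$*, if there are $C$-definable maps $a_k,b_k$ that send $A^\circ$ into $\Gamma^\circ$, so that
$$f(su^{-1})=a_1(s)\,b_1(u)\cdots a_n(s)\,b_n(u)\qquad\text{for all } s,u\in A^\circ .$$
The length can always be increased by adding trivial factors. Constant maps and definable homomorphisms are split. So are pointwise products, pointwise inverses, and finite tuples of split maps.

**Lemma 3.** *Let $f$ be split over $C$, of length $n$, and let $t\in A^\circ$ be generic over $C$. Then every equational formula in $[f(t)]_n$ belongs to $[f(1)]_n$.*

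*Proof:* Let $s_1,s_2,\dots$ be independent generic elements of $A$ over $C$. Let $(r_1,\dots,r_{2n-1})$ be generic in $\Gamma^{2n-1}$ over $C$ and all the $s_i$. Put $r_0=r_{2n}=1$, and
$$x_i=\big(r_{2k-2}^{-1}\,a_k(s_i)\,r_{2k-1}\big)_{k=1}^n,\qquad y_j=\big(r_{2k-1}^{-1}\,b_k(s_j)\,r_{2k}\big)_{k=1}^n .$$
Multiply the entries of $x_i$ and $y_j$ alternately. The full product is $f(s_is_j^{-1})$. For $k<2n$, the product of the first $k$ factors is $c_kr_k$, where $c_k\in\Gamma^\circ$ is definable over $Cs_is_j$. These partial products therefore form a generic tuple over $Cs_is_j$, and $(x_i;y_j)$ realizes $[f(s_is_j^{-1})]_n$.

For $i\ne j$ the element $s_is_j^{-1}$ is generic over $C$, so this type is $[f(t)]_n$. For $i=j$ it is $[f(1)]_n$. If $\psi$ belongs to the first type and not to the second, then $\psi(x_i;y_j)$ holds exactly when $i\neq j$. The sets $\bigcap_{j\le k}\psi(x;y_j)$ are then strictly decreasing, so $\psi$ is not equational. ∎

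**Lemma 4.** *Let $\Delta\le\Gamma$ be definable over $M$, and let $f:A^\circ\to\Gamma^\circ$ be split over $C$, with values in $\Delta^\circ$. Suppose that $f(1)$ is generic in $\Delta$ over $M$. If $t$ is generic over $C$, then $f(t)$ is generic in $\Delta$ over $M$.*

*Proof:* The map $e:\Delta^\circ\to\Gamma^\circ$, $e(y)=f(t)y$, is split over $Mf(t)$. We may give $e$ and $f$ the same length $n$. If $y$ is generic in $\Delta$ over $Mf(t)$, then so is $e(y)$. Hence $[e(y)]_n=[f(1)]_n$, while $e(1)=f(t)$.

By lemma 3, applied to $f$ and to $e$, the types $[f(t)]_n$ and $[f(1)]_n$ contain the same equational formulas. Since $T$ is equational they coincide, and so $\operatorname{tp}(f(t)/M)=\operatorname{tp}(f(1)/M)$. ∎

Lemma 4 gives genericity only over $M$. To obtain it over $t$ as well, we apply the lemma to many maps at once, all evaluated at the same $t$.

**Proposition 5.** *Let $A$, $\Delta\le\Gamma$ and $H:A\times\Delta\to\Delta$ be definable over $M$. Suppose that for every $z\in\Delta^\circ$ we have $H(1,z)=z$, and that $t\mapsto H(t,z)$ sends $A^\circ$ into $\Delta^\circ$ and is split over $Mz$ as a map into $\Gamma^\circ$. If $t\in A^\circ$ and $z\in\Delta^\circ$ are independent and generic over $M$, then $H(t,z)$ is generic in $\Delta$ over $Mt$.*

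*Proof:* Let $z_i$, $i<|T|^+$, be independent generic elements of $\Delta$ over $M$. Let $t$ be generic over $M$ and all the $z_i$, and put $h_i=H(t,z_i)$.

For a finite set $I$ of indices, the map $s\mapsto(H(s,z_i))_{i\in I}$ into $(\Gamma^I)^\circ$ is split. Its value at $1$ is generic in $\Delta^I$ over $M$. By lemma 4, so is $(h_i)_{i\in I}$. Thus the $h_i$ are independent generic elements over $M$.

By local character there is a set $J$ of at most $|T|$ indices, so that $t$ is independent from the whole sequence $(h_i)$ over $M\cup\{h_j:j\in J\}$. For $i\notin J$, transitivity shows that $h_i$ is independent from $t$ over $M$. Hence $h_i$ is generic over $Mt$. This proves the proposition, since all independent generic pairs have the same type over $M$ as $(t,z_i)$. ∎

*Proof of theorem 2:* Take $A=G^m$, $\Delta=\Gamma=G$ and $H=w$. The exponent sum is $1$, so $w(1,\dots,1,z)=z$. For $z\in G^\circ$, the map $w(\cdot,z)$ is a product of constants, coordinate projections and their inverses, so it is split over $Mz$. Proposition 5 applies. ∎

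The finite index subgroups in theorem 1 need not be definable. The next lemma deals with this.

**Lemma 6.** *Let $X\in p_\Gamma$ be definable over $M$.*

(i) *There is a finite index subgroup $\Gamma_1\le\Gamma$, definable over $M$, so that $gX,Xg\in p_\Gamma$ for all $g\in\Gamma_1$.*

(ii) *For every finite index subgroup $\Lambda\le\Gamma(M)$, the set $X(M)\cap\Lambda$ is syndetic in $\Lambda$.*

*Proof:* Let $\Gamma_1$ consist of the elements $g$ such that, for all $a\in\Gamma$,
$$gaX\in p_\Gamma\iff aX\in p_\Gamma,\qquad Xag\in p_\Gamma\iff Xa\in p_\Gamma .$$
This is a subgroup, definable over $M$. It contains $\Gamma^\circ$, so it has finite index and belongs to $p_\Gamma$. This gives (i).

Choose a finite set $R\subset\Gamma_1(M)$ with $\Gamma_1(M)\subset\Lambda R^{-1}$. The set $Y=\Gamma_1\cap\bigcap_{r\in R}Xr^{-1}$ belongs to $p_\Gamma$, so $Y(M)$ is syndetic in $\Gamma(M)$. Since $Y(M)\subset(X(M)\cap\Lambda)R^{-1}$, part (ii) follows. ∎

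From now until the end of the proof of theorem 1, $G$ denotes the given abstract group, i.e., the group of $M$-points. We will use the words
$$w_N(t,z)=(ztz^{-1}t)^Nz=z\,(tz^{-1}\cdot tz)^N,\qquad N\ge1 .$$
They have exponent sum $1$ in $z$, and they satisfy
$$w_N(t,t^kvt^l)=t^k\,w_N(t,v)\,t^l. \tag{1}$$

**Corollary 7.** *Let $G$ be interpretable in an equational theory, let $G_0$ be a normal subgroup of finite index, and fix $N$. Put $I_t=\{w_N(t,z):z\in G_0\}$. There is a syndetic subset $P$ of $G_0$ with the following property. For every $t\in P$ there is a finite index subgroup $G_1\le G_0$, so that $I_t\cap g^{-1}I_t$ is syndetic in $G_0$ for all $g\in G_1$.*

*Proof:* Let $X_t$ be the image of the definable map $w_N(t,\cdot)$. The set $\{t:X_t\in p_G\}$ is definable over $M$, and by theorem 2 it belongs to $p_G$. Its trace $P$ on $G_0$ is syndetic by lemma 6(ii).

Let $t\in P$. Since $w_N(t,z)\equiv z$ modulo $G_0$, the trace of $X_t$ on $G_0$ is $I_t$. By lemma 6(i), $X_t\cap g^{-1}X_t\in p_G$ for all $g$ in a finite index subgroup of $G_0$. Now apply lemma 6(ii) again. ∎

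We start with part (1) of theorem 1, where the obstruction is a congruence.

**Proposition 8.** *Suppose that a finite index subgroup $G_0\le G$ acts on a simplicial tree, and contains hyperbolic elements $a,b$ with disjoint axes. Then $G$ is not interpretable in an equational theory.*

*Proof:* Suppose that it is. Replacing $a,b$ by powers, we may assume that $G_0$ is normal. No end of the tree is fixed by non-trivial powers of both $a$ and $b$. So every end has an infinite orbit under every finite index subgroup of $G_0$. We write $\tau(g)$ for the translation length of a hyperbolic element $g$, and $g^\pm$ for its attracting and repelling ends. Let $N\ge1$ be the distance between the axes of $a$ and $b$, and apply corollary 7 to $w_N$.

We first find a hyperbolic element in $P$. Write $G_0=PE$ with $E$ finite, and choose $u\in G_0$ with $ue^{-1}a^+\ne a^-$ for all $e\in E$. Let $U$ be a half-tree that contains $a^+$, so small that no $ue^{-1}U$ contains $a^-$. For large $n$, each $a^nue^{-1}$ maps $U$ properly into itself, and is therefore hyperbolic. One of these elements lies in $P$, and we call it $t$. Let $L$ be its axis, and put $\rho(g)=d(L,gL)$.

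We claim that if $h\in I_t$ and $\rho(h)$ is large enough, then
$$\rho(h)\equiv 2N\tau(t)\pmod{2N+1}. \tag{2}$$
Let $h=w_N(t,z)$, and fix $o\in L$. If $zL$ meets $L$, then $z=t^kvt^l$ with $d(o,vo)\le2\tau(t)$. By (1), $\rho(h)=\rho(w_N(t,v))$ is then bounded independently of $z$.

Suppose that $\rho(z)>0$. Write $h=c_1\cdots c_{2N+1}$, where the factors are $z,tz^{-1},tz,\dots,tz$, and put $L_j=c_1\cdots c_jL$, $L_0=L$. Consecutive lines $L_j$ are at distance $\rho(z)$. For $0<j<2N+1$, the line $L_{j+1}$ is the image of $L_{j-1}$ under a conjugate of $t$ with axis $L_j$. So the bridges from $L_j$ to $L_{j-1}$ and to $L_{j+1}$ leave $L_j$ at two points that are $\tau(t)$ apart. The bridges and these segments concatenate, without backtracking, to the bridge from $L$ to $hL$. Hence $\rho(h)=(2N+1)\rho(z)+2N\tau(t)$, which proves (2).

Let $G_1$ be the subgroup that corollary 7 associates with $t$, and choose $n\geq1$ with $a^n,b^n\in G_1$. Since the axes are at distance $N$, we have
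$$\tau(a^nb^n)=\tau(a^n)+\tau(b^n)+2N .$$
So $G_1$ contains a hyperbolic element $g$ for which $\tau(g)$ is not divisible by $2N+1$. After conjugating $g$ in $G_1$, we may assume that $g^+$ is not an end of $L$.

Put $Y=I_t\cap g^{-1}I_t$, and write $G_0=YE'$ with $E'$ finite. Choose $u'\in G_0$ so that $g^-$ is not an end of any of the lines $u'e^{-1}L$, $e\in E'$. For some $e\in E'$, the element $y_k=g^ku'e^{-1}$ lies in $Y$ for infinitely many $k>0$.

On the oriented axis of $g$, the projection of $L$ is bounded above, and the projection of $u'e^{-1}L$ is bounded below. Therefore $\rho(y_k)=k\tau(g)+\mathrm{const}$ for all large $k$. If $k$ is large and $y_k\in Y$, then both $y_k$ and $y_{k+1}=gy_k$ satisfy (2). Hence $2N+1$ divides $\tau(g)$, a contradiction. ∎

In a general hyperbolic space distances are known only up to bounded errors, and we replace the congruence by an estimate on quasimorphisms. We consider an isometric action on a geodesic space with base point $o$, and write $|g|=d(o,go)$. We take $\delta$-hyperbolicity to mean that Gromov products satisfy $(x|z)_u\ge\min\{(x|y)_u,(y|z)_u\}-\delta$. The first lemma is standard.

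**Lemma 9.** *Let $x_0,\dots,x_r$ be points with $(x_{i-1}|x_{i+1})_{x_i}\le R$ for $0<i<r$, and $d(x_{i-1},x_i)>2R+2\delta$ for $1<i<r$. Then $(x_0|x_{i+1})_{x_i}\le R+\delta$ for $0<i<r$, and*
$$d(x_0,x_r)\ge\sum_{i=1}^r d(x_{i-1},x_i)-2r(R+\delta).$$

*Proof:* The first bound holds for $i=1$. If it holds for $i-1$, then
$$(x_0|x_{i-1})_{x_i}=d(x_{i-1},x_i)-(x_0|x_i)_{x_{i-1}}>R+\delta .$$
Since $(x_{i-1}|x_{i+1})_{x_i}\le R$, hyperbolicity forces $(x_0|x_{i+1})_{x_i}\le R+\delta$. Summing these bounds gives the second assertion. ∎

**Lemma 10.** *Let $t$ be loxodromic, and let $\phi$ be a homogeneous quasimorphism with $\phi(t)=0$ and $|\phi(g)|\le|g|$ for all $g$. For every $N$ there is a constant $C$, so that for all $z$,*
$$(2N+1)\,|\phi(w_N(t,z))|\le|w_N(t,z)|+C .$$

*Proof:* By the Morse lemma, all geodesics $[o,t^jo]$ lie within some distance $\mu$ of the orbit $\langle t\rangle o$. Let $x$ be a point with
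$$d(x,o)\le d(x,\langle t\rangle o)+1. \tag{3}$$
The distance from $x$ to $[o,t^jo]$ is at most $(o|t^jo)_x+2\delta=d(x,o)-(x|t^jo)_o+2\delta$. Hence
$$(x|t^jo)_o\le R_1:=\mu+2\delta+1\qquad\text{for all } j. \tag{4}$$

Fix $n\ge1$ with $|t^n|>2R_1+2\delta$. By (4), lemma 9 applies to the points $t^nx,t^no,o,x$, and gives $(x|t^nx)_o\le R_1+\delta$. For $0\le i<n$ we have $(t^ix|t^{i+1}x)_o\ge(x|tx)_o-n|t|$. So hyperbolicity gives $(x|t^nx)_o\ge(x|tx)_o-n|t|-n\delta$. Therefore
$$(x|tx)_o\le R_2:=R_1+\delta+n(|t|+\delta). \tag{5}$$

Write $z=t^kvt^l$, where $|v|$ is within $1$ of its infimum over the double coset $\langle t\rangle z\langle t\rangle$. Then both $vo$ and $v^{-1}o$ satisfy (3). By (1), $h=w_N(t,z)$ is the product of the $2N+3$ factors
$$t^k,\ \ v,\ \ tv^{-1},\ \ tv,\ \ \dots,\ \ tv^{-1},\ \ tv,\ \ t^l .$$
Let $x_i$ be the image of $o$ under the product of the first $i$ factors. The Gromov product at the junction of consecutive factors $c,c'$ is $(c^{-1}o|c'o)_o$. Since $d(v^{\pm1}t^{-1}o,v^{\pm1}o)=|t|$, (4) and (5) bound each of these products by $R=R_2+|t|$. Each of the $2N+1$ inner segments has length at least $|v|-|t|$. If $|v|>2R+2\delta+|t|$, lemma 9 gives
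$$|h|\ge(2N+1)|v|-C_1,$$
with $C_1$ independent of $z$. After enlarging $C_1$, this also holds for the remaining $v$.

Finally, $\phi(t)=0$ and $\phi(v^{-1})=-\phi(v)$. So $|\phi(h)-\phi(v)|$ is at most $4N+2$ times the defect of $\phi$. As $|\phi(v)|\le|v|$, the lemma follows. ∎

**Proposition 11.** *Suppose that a finite index subgroup $G_0\le G$ acts on a geodesic hyperbolic space, and has linearly independent homogeneous quasimorphisms $\phi_1,\phi_2$ with $|\phi_i(g)|\le|g|$ for all $g$. Then $G$ is not interpretable in an equational theory.*

*Proof:* Suppose that it is. By homogeneity, $\phi_1$ and $\phi_2$ remain independent on finite index subgroups, so we may assume that $G_0$ is normal. Let
$$\Phi=\{\alpha\phi_1+\beta\phi_2:|\alpha|+|\beta|=1\},$$
and choose $g_1,g_2$ so that the matrix $(\phi_i(g_j))$ is invertible. By compactness there is an $N$ such that every $\phi\in\Phi$ satisfies
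$$(2N+1)|\phi(g)|>|g|\qquad\text{for some } g\in\{g_1,g_2\}. \tag{6}$$

Apply corollary 7 to $w_N$. For any element $g$, a syndetic set contains $g^ne$ for some fixed $e$ and infinitely many $n>0$. So $\phi_1$ is unbounded on $P$, and there is $t\in P$ with $\phi_1(t)\ne0$. This $t$ is loxodromic, because $|t^j|\ge|j|\,|\phi_1(t)|$.

Choose $\phi\in\Phi$ with $\phi(t)=0$, and then $g$ as in (6). The set $I_t$ is syndetic, so it contains $g^ne$ for a fixed $e$ and infinitely many $n>0$. For these $n$, lemma 10 gives
$$(2N+1)\,n\,|\phi(g)|\le n|g|+O(1),$$
which contradicts (6). ∎

Proposition 11 implies part (2) of theorem 1. An acylindrically hyperbolic group acts acylindrically and non-elementarily on a hyperbolic graph ([Os], theorem 1.2), and such an action satisfies the condition WPD of Bestvina and Fujiwara. For every WPD action they construct infinitely many quasimorphisms that are linearly independent modulo bounded functions (see theorem 1, its proof, and proposition 6 in [Be-Fu]). Each is a difference of two counting functions with values in $[0,|g|]$. Their homogenizations are therefore independent and bounded by $|g|$. We pull the action and two of these quasimorphisms back to the finite index subgroup of $G$.

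Parts (3) and (4) of theorem 1 follow from a computation in finite groups.

**Proposition 12.** *Let $G$ be interpretable in an equational theory. Then $G$ has a finite index subgroup all of whose finite quotients are solvable, and $G$ satisfies a positive sentence that fails in some finite group.*

*Proof:* Let $w(s,t,z)=zsz^{-1}tz$. Call a finite group *good* if $w(s,t,\cdot)$ is a bijection of it for all $s,t$. Injectivity passes to subgroups and surjectivity passes to quotients, so subquotients of good groups are good.

The affine group $\mathbb F_q\rtimes\mathbb F_q^\times$ is not good for $q\ge3$. Indeed, let $s$ and $t$ be the multiplications by $\lambda\neq0,1$ and by $\nu=1-\lambda^{-1}$. If $z$ is the translation by $x$, then $w(s,t,z)(st)^{-1}$ is the translation by $(1-\lambda+\lambda\nu)x=0$. For $q=3,4,5$ these affine groups are $S_3$, $A_4$ and $Sz(2)$.

A finite non-solvable group has a minimal simple subquotient. By Thompson's theorem [Th], that subquotient is $PSL_3(3)$, a group $PSL_2(q)$, or a Suzuki group. The first contains $S_3$. The second contains $S_3$ for even $q$ and $A_4$ for odd $q$. The third contains $Sz(2)$. Hence good groups are solvable.

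By theorem 2 and lemma 6(i), $G$ has a normal finite index subgroup $G_1$, so that $\gamma^{-1}S_w$ belongs to the principal generic type of $G^3$ for every $\gamma\in G_1^3$. Let $G_2$ be normal of finite index in $G_1$. By lemma 6(ii), $S_w$ meets every coset of $G_2^3$ in $G_1^3$. If $s,t$ and $w(s,t,z)$ lie in $G_1$, then so does $z$. Thus $w(s,t,\cdot)$ is surjective on $G_1/G_2$ for all $s,t\in G_1/G_2$. So $G_1/G_2$ is good, and hence solvable.

Since $S_w$ is syndetic, for some $k$ the group $G$ satisfies the positive sentence
$$\exists e_1,\dots,e_k\ \ \forall y\ \ \bigvee_{i=1}^k\ ye_i\in S_w ,$$
in which $y$ and the $e_i$ are triples. This sentence fails in $(S_3)^k$. Given the $e_i$, choose the $i$-th coordinate of $y$ so that the $i$-th coordinate of $ye_i$ lies outside $S_w(S_3)$. ∎

For part (5) we also need to treat solvable groups. The next lemma is not new in substance, as it goes back to Noskov's work on finitely generated virtually solvable groups [No]. We include a direct proof. The classical facts on linear groups that we use can be found in [We].

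**Lemma 13.** *A finitely generated, virtually solvable, linear group $G$ with a stable theory is virtually abelian.*

*Proof:* Let $X\subset G$ be definable and non-empty, let $g\in G$, and put $X_n=\{[x,g^n]:x\in X\}$. Suppose that $X_{nk}\subset X_n$ for all $n,k\ge1$. We claim that a positive power of $g$ centralizes $X$. The sets $X_n$ are uniformly definable, so by stability the chain $X_{m!}$ stabilizes. Hence there is an $n$ with $X_n=X_{nk}$ for all $k$. Then $X_n$ has trivial image in every finite quotient of $G$. Since $G$ is residually finite, $X_n=\{1\}$, as claimed.

We argue by induction on the derived length of a solvable normal subgroup of finite index. Let $B_0$ be the last non-trivial term of its derived series, and let $B=C_G(C_G(B_0))$. This is an abelian normal subgroup that contains $B_0$. As a centralizer in a linear group, it is Zariski closed and definable. So $G/B$ is linear and stable, and by induction it is virtually abelian.

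The claim applies to $X=B$ and every $g\in G$, because $[x,g^{nk}]=[\,\prod_{i<k}x^{g^{ni}},g^n]$ for $x\in B$. Thus $G/C_G(B)$ is a finitely generated, virtually solvable torsion group, and so it is finite. It follows that $G$ has a torsion-free finite index subgroup $G_0$ that is nilpotent of class at most $2$.

Let $g\in G_0$, let $D=C_G(Z(G_0))$, and let $X=\{x\in D:[x,g]\in Z(D)\}$. This is a definable subgroup that contains $G_0$, and $[x,g^{nk}]=[x^k,g^n]$ for $x\in X$. By the claim there is an $n\geq1$ with $[x,g]^n=[x,g^n]=1$ for all $x\in G_0$. Since $G_0$ is torsion-free, it is abelian. ∎

Now let $G$ be a finitely generated linear group that is interpretable in an equational theory. Then $G\le GL_n(R)$ for a finitely generated domain $R$. The residue fields of $R$ at maximal ideals are finite, and these ideals intersect in $0$. By proposition 12, a finite index subgroup $G_1$ has solvable image in every $GL_n(R/\mathfrak m)$. By Zassenhaus' theorem, the derived lengths of these images are bounded in terms of $n$. Hence $G_1$ is solvable, and by lemma 13, $G$ is virtually abelian. This proves part (5), and completes the proof of theorem 1. ∎

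Conversely, a finitely generated virtually abelian group has a definable abelian normal subgroup of finite index. With parameters, it is bi-interpretable with this subgroup, viewed as a module over the finite quotient, and theories of modules are equational. So *a finitely generated linear group is equational if and only if it is virtually abelian.*

One would like to remove linearity from this statement, and we have not been able to do so. A counterexample must avoid all the conditions of theorem 1. Unimodular equations alone do not seem to suffice. Klyachko, Mikheenko and Olshanskii [KMO] show that every finitely generated non-nilpotent linear group has an unsolvable unimodular equation. However, they also record Osin's observation that there are finitely generated non-nilpotent groups in which all such equations are solvable.

Proposition 5 applies to fields as well. The stable fields conjecture predicts that every infinite stable field is separably closed. It is known for large fields [JTWY], and it was recently proved in positive characteristic [CFTY]. The next theorem is therefore new only in characteristic $0$. Encoding multiplication by commutators, as we do below, is a device from [BO-Cl]. The last step of the proof follows the strategy of [JTWY].

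**Theorem 14.** *Every infinite field that is interpretable in an equational theory is separably closed.*

*Proof:* Let $K$ be the field, defined over $M$. Its additive group is connected [Po], so $K^n$ has a unique generic type, which is invariant under affine bijections.

Let $g:K^n\to K^n$ be a polynomial map over $K(M)$, whose Jacobian is invertible at some point of $K(M)^n$. We claim that the image of $g$ belongs to the generic type. After affine changes of coordinates, we may assume that $g(0)=0$ and that the differential at $0$ is the identity. Then $H(t,z)=t^{-1}g(tz)$ is a polynomial map, and $H(0,z)=z$.

Let $U$ be the group of upper unitriangular $3\times3$ matrices over $K$. It is generated by the connected subgroups of the matrices $x(a)=I+aE_{12}$ and $y(b)=I+bE_{23}$, so it is connected. Take $A=(K,+)$ and $\Gamma=U^n$, and let $\Delta\cong K^n$ be the center of $\Gamma$. Each coordinate of $H(s-u,z)$ is a sum of terms $cs^iu^j$, with $c$ definable over $Mz$, and
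$$x(cs^i)\,y(u^j)\,x(-cs^i)\,y(-u^j)=I+cs^iu^jE_{13}.$$
Hence $H(\cdot,z)$ is split over $Mz$ as a map into $\Gamma$. By proposition 5, $H(t,z)$ is generic over $Mt$ for independent generic $t$ and $z$. So is $g(tz)=tH(t,z)$, which proves the claim.

Suppose that $K(M)$ has a separable extension $K'$ of degree $n\ge2$. Identify both $K'$ and the space of monic polynomials of degree $n$ with $K(M)^n$. Let $\sigma(x_1,\dots,x_n)=\prod_i(X-x_i)$, and let $\chi$ send an element of $K'$ to its characteristic polynomial. The Jacobian of $\sigma$ is invertible wherever the $x_i$ are distinct. Over the separable closure, $\chi$ is the composition of a linear isomorphism with $\sigma$, so its Jacobian is invertible at a primitive element.

By the claim, the generic monic polynomial lies in the images of both maps. Its coefficients are algebraically independent over $K(M)$, so its discriminant is non-zero. Since $M$ is a model, there is an $\alpha\in K'$ whose characteristic polynomial has $n$ distinct roots in $K(M)$. Then $\alpha\in K(M)$, and its characteristic polynomial is $(X-\alpha)^n$, a contradiction. ∎

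Separably closed fields are equational [MP-Zi1]. Hence an infinite field is equational if and only if it is separably closed.

&nbsp;
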